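\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\ua}{u_{\mathrm{ap}}}
\newcommand{\ain}{a_{\mathrm{in}}}
\newcommand{\aout}{a_{\mathrm{out}}}
\newcommand{\bra}[1]{\langle #1\rangle}
\newcommand{\nr}[1]{\| #1\|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Final state problem for NLKG]{Non-uniqueness of asymptotically free
solutions to the defocusing Klein-Gordon equation below the mass-critical power}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35P25; Secondary 35A02, 35B40, 35L71.}
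\keywords{Nonlinear Klein-Gordon equation; Wave operator; Non-uniqueness}

\begin{abstract}
We study the final state problem for the defocusing equation
\[
u_{tt}-\Delta u+u+|u|^{p-1}u=0
\]
in dimensions $d=2,3,4$. From the mass-critical power $p=1+4/d$ upwards,
the classical theory provides wave operators on the energy space.
We prove that uniqueness fails for every smaller short-range power,
that is, for $1+2/d<p<1+4/d$. A dense set of finite energy free waves has
the property that each of them is asymptotic to a continuum of solutions.
Hence the wave operator is not well-defined on any non-empty open subset of the
energy space. Such free waves can be taken arbitrarily small in
$H^{s,\sigma}\oplus H^{s-1,\sigma}$ for any $s$ and any
$\sigma<2/(p-1)-d/2$.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the final state problem for the equation
\begin{equation}\label{NLKG}
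\partial_t^2u-\Delta u+u+F(u)=0,\qquad F(u)=\lambda|u|^{p-1}u,
\end{equation}
where $u$ is a real function on $\R\times\R^d$ and $\lambda>0$.
Multiplying $u$ by a constant, we normalize $\lambda$ by
\begin{equation}\label{norm}
\frac1\pi\int_0^{2\pi}F(\cos\theta)\cos\theta\,d\theta=1 .
\end{equation}
Except when we describe earlier work, we assume that
\begin{equation}\label{range}
d\in\{2,3,4\},\qquad 1+\frac2d<p<1+\frac4d .
\end{equation}

Some notation is needed to formulate the problem.
Let $\bra{x}=\sqrt{1+|x|^2}$, $\omega=\sqrt{1-\Delta}$ and
$\D={}^t(1,\partial_t)$, and let $\nr{\cdot}_r$ be the norm of $L^r(\R^d)$.
The space $\mh^{s,\sigma}=H^{s,\sigma}\oplus H^{s-1,\sigma}$ consists of the
real pairs $\Phi={}^t(\Phi_1,\Phi_2)$ with
\[
\nr{\Phi}_{\mh^{s,\sigma}}
=\nr{\bra{x}^\sigma\omega^{s-1}(\omega\Phi_1+i\Phi_2)}_2<\infty ,
\]
and $\mh=\mh^{1,0}$ is the energy space. We write $U(t)$ for the free
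Klein-Gordon group on $\mh$. Under (\ref{range}), the map $F:H^1\to L^2$ is
Lipschitz on bounded sets and the energy is coercive, so the Cauchy problem is
globally well-posed in $\mh$. By a solution we mean a global one with
$\D u\in C(\R;\mh)$. For $\Phi\in\mh$, set
\[
\mathcal W(\Phi)=\Bigl\{u\,;\ u\text{ is a solution and }
\lim_{t\to+\infty}\nr{\D u(t)-U(t)\Phi}_{\mh}=0\Bigr\}.
\]
The wave operator $\Phi\mapsto\D u(0)$ is well-defined on a subset of $\mh$
if $\mathcal W(\Phi)$ has exactly one element for each $\Phi$ in that subset.

Strauss \cite{Strauss} constructed the wave and scattering operators near $0$
in $\mh$ for $1+4/d\le p\le1+4/(d-1)$. For energy-subcritical $p\ge 1+4/d$,
the wave operators are now known to be bijections of $\mh$
(see \cite{Brenner,GV,Nak99} and, for the endpoint, \cite{KSV,CGM}).
Powers $p\le1+2/d$ are of long range \cite{Glassey,Matsumura}.
In between, the scattering operator has been constructed for small states in
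weighted spaces. Hayashi and Naumkin did this for $d=1,2$ in \cite{HN09}, and for
$d\ge3$, $p>1+4/(d+2)$ with the weight $\sigma=1$ in \cite{HN08}.
Very recently, Sasaki \cite{Sasaki} treated the remaining powers
$5/3<p\le9/5$ for $d=3$ in the space $\mh^{5h/3,h}$, where
\[
h=\frac2{p-1}-\frac d2 .
\]
He also showed that the estimate of order $p$ for the scattering operator
fails for weights below $h$.

These results leave open whether the wave operator itself exists without a
weight, or with a weight below $h$. For the mass-subcritical Schr\"odinger
equation, Nakanishi \cite{Nak01} found solutions with arbitrary final states
by a compactness argument which does not give uniqueness. Uniqueness was later
obtained for almost every randomized final state, in suitable classes and
ranges of powers \cite{Murphy,NY}. We show that for (\ref{NLKG}) uniqueness is
false throughout (\ref{range}).

\begin{theorem}\label{thm:main}
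Assume (\ref{range}). There is a set $\mathcal B\subset\mh$ with the following
properties.
\begin{enumerate}[(1)]
\item For any $\Phi\in\mathcal B$, the set $\mathcal W(\Phi)$ contains a family
$(u_\nu)_{\nu\in[-1,1]}$ such that $\nu\mapsto\D u_\nu(0)\in\mh$ is continuous
and injective.
\item $\mathcal B$ is dense in $\mh$.
\item For any $s\in\R$, $0\le\sigma<h$ and $\varepsilon>0$, there is a radial
$\Phi\in\mathcal B$ with $\nr{\Phi}_{\mh^{s,\sigma}}<\varepsilon$.
For this $\Phi$, the solutions $u_\nu$ with $\nu\neq0$ are not radial.
\end{enumerate}
\end{theorem}

\begin{rem}
By (2), the lower bound $p\ge1+4/d$ in the energy space theory is sharp.
By (3), the wave operator is not well-defined on any neighborhood of $0$ in
$\mh^{s,\sigma}$ if $s\ge1$ and $0\le\sigma<h$. This complements the result of
\cite{Sasaki} at $\sigma=h$. Since $h>1$ exactly when $p<1+4/(d+2)$, it also shows that
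the weight $\sigma=1$ of \cite{HN08} does not suffice below that power for
$d=3,4$. The same statements hold as $t\to-\infty$ by time reversal.
\end{rem}

\begin{rem}
Uniqueness is understood among all finite energy solutions. We do not claim
that $\D u_\nu(t)$ lies in the weighted space of (3). The theorem does not
decide whether every finite energy solution scatters, and the dimensions $d=1$
and $d\ge5$ are not treated.
\end{rem}

Here is the plan of the proof. The defect of uniqueness comes from the region
$|x|\lesssim\sqrt t$. There we have $u\approx\Re(e^{-it}\psi)$, where
\begin{equation}\label{NLS}
2i\partial_t\psi+\Delta\psi=f(\psi),\qquad f(z)=|z|^{p-1}z\quad(z\in\C).
\end{equation}
We construct self-similar solutions of (\ref{NLS}) which spread like
$\sqrt{2bt}$. As $b\to0$, their profiles converge to a radial solution of
$\Delta P+P=f(P)$. We choose this solution so that it has a dark ring of large
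radius, which is transversally unstable. For small $b$, the instability gives a
linearized perturbation which decays faster than $t^{-h/2}$, the mass scale of
the region. Such a perturbation is invisible in the final state.
Equation (\ref{NLKG}) has no scaling symmetry, so we glue the self-similar
solution to a relativistic outer wave. We then show that the Klein-Gordon flow
around the resulting approximate solution inherits an exponential dichotomy.

Several of these ideas have earlier sources. Non-uniqueness by way of an unstable
self-similar solution is the scheme of Jia and \v Sver\'ak \cite{JS}
(see also \cite{DS} for the Ginzburg-Landau equation). Obtaining the instability from
a steady state, by making the self-similar drift small, is due to Vishik
\cite{Vishik} and Albritton, Bru\'e and Colombo \cite{ABC}. The transverse
instability of dark solitons goes back to \cite{KT}; see also \cite{RT}.
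Self-similar profiles with a quadratic phase appear in \cite{KW}, radial
Helmholtz solutions in \cite{MMP}, and the limit (\ref{NLS}) in \cite{MN}.
The outer ansatz with a corrector for the higher harmonics is modeled on
\cite{LS,MS}.

Section 2 contains linear tools. The self-similar solutions are studied in
Section 3, and the approximate solution is built in Section 4.
Section 5 deals with the linearized Klein-Gordon flow, and Section 6 completes
the proof of Theorem \ref{thm:main}.

\section{Preliminaries}
We use the unitary Fourier transform and write $\Box=\partial_t^2-\Delta$.
Constants implied by $\lesssim$, $\sim$ and $O(\cdot)$ may depend on parameters
which have already been fixed. Put
\[
\gamma=\frac{d(p-1)}2,\qquad \mu=\frac d2-h .
\]
By (\ref{range}), we have
\begin{equation}\label{exps}
1<\gamma<2,\quad \gamma<p,\quad 0<h<\frac d2\le2,\quad
\mu(p-1)=2\gamma-2,\quad h(p-1)=2-\gamma .
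\end{equation}
We regard $X=L^2(\R^d;\C)$ as a real Hilbert space, and $f'(z)$ as a real-linear
map on $\C$. Spectral notions for operators on $X$ refer to the complexification
of $X$. A function is called odd if it is odd in the second coordinate.
For an interval $I$, define
\[
\nr{v}_{Z(I)}=\nr{\D v}_{L^\infty(I;\mh)}+\nr{v}_{L^{2p/\gamma}(I;L^{2p})}.
\]

\begin{prop}\label{prop:St}
If $(\Box+1)v=G$ on $I$ and $t_*\in I$, then
\[
\nr{v}_{Z(I)}\le C\bigl(\nr{\D v(t_*)}_{\mh}+\nr{G}_{L^1(I;L^2)}\bigr),
\]
where $C$ is independent of $I$.
\end{prop}

\begin{proof}
The Strichartz estimate \cite{GV,MNO} bounds the $L^qL^r$-norm of a free wave by
the $\mh^{s,0}$-norm of its data, provided that $2<q<\infty$, $2/q=d(1/2-1/r)$ and
$s=\frac{d+2}2(\frac12-\frac1r)$. For $r=2p$, we have $q=2p/\gamma>2$ and
$s<(d+2)/(d+4)<1$. It remains to apply Duhamel's formula.
\end{proof}

For $g\in L^2(\R^d;\C)$, define $\Phi[g]\in\mh$ by
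\[
\omega\Phi[g]_1+i\Phi[g]_2=e^{i\pi d/4}\mathcal F^{-1}g .
\]
The map $g\mapsto\Phi[g]$ is an isometry onto $\mh$. For $|x|<t$, we write
$\rho=\sqrt{t^2-|x|^2}$.

\begin{prop}\label{prop:SP}
Let $g\in L^2$ and $\Phi\in\mh$. Then $\Phi=\Phi[g]$ if and only if
\[
\lim_{t\to\infty}\bigl\|(U(t)\Phi)_1
-\mathbf 1_{\{|x|<t\}}\Re\bigl(e^{-i\rho}\rho^{-d/2}g(x/\rho)\bigr)\bigr\|_2=0 .
\]
\end{prop}

\begin{proof}
We have $(U(t)\Phi[g])_1=\Re(e^{i\pi d/4}e^{-it\omega}\omega^{-1}\mathcal F^{-1}g)$.
For $g\in C_c^\infty$, the limit follows from the stationary phase formula
\cite[Section 7.7]{Hor}. It extends to $g\in L^2$ because
$\nr{\rho^{-d/2}g(x/\rho)}_{L^2(|x|<t)}=\nr{\bra{\xi}^{-1}g}_2$.
For the converse, note that
$\nr{\Re e^{-it\omega}\phi}_2^2\to\nr{\phi}_2^2/2$ by the Riemann-Lebesgue lemma.
Hence a free wave which tends to $0$ in $L^2$ vanishes.
\end{proof}

\begin{prop}\label{prop:LC}
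Let $\Omega_n$ be the Fourier multiplier with symbol $|\xi|^2/2$, or with symbol
$L_n^2(\sqrt{1+|\xi|^2/L_n^2}-1)$, where $L_n\to\infty$. Let $w$ be a bounded
function on $\R^d$ which tends to $0$ at infinity. If $\zeta_n\rightharpoonup0$ in
$X$, then
\[
\int_I\nr{w\,e^{-i\tau\Omega_n}\zeta_n}_2\,d\tau\to0
\]
for any bounded interval $I$.
\end{prop}

\begin{proof}
We may assume that $w$ is the indicator function of $\{|y|\le R\}$.
By \cite[Theorem 7.1.26]{Hor} and scaling,
$\nr{\widehat{\phi\,dS}}_{L^2(|y|\le R)}^2\le CR\nr{\phi}_{L^2(dS)}^2$ for all
spheres centered at $0$. Polar coordinates and Plancherel's theorem in $\tau$ give
\[
\int_\R\nr{w\,e^{-i\tau\Omega_n}\zeta}_2^2\,d\tau
\le CR\int\frac{|\widehat\zeta(\xi)|^2}{|\nabla\Omega_n(\xi)|}\,d\xi .
\]
For large $n$, the frequencies $|\xi|\ge K$ therefore contribute $O(R/K)$ to this
square integral. The part with $|\xi|\le K$ is uniformly bounded in $(\tau,y)$,
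and it tends to $0$ pointwise, since the symbols converge locally uniformly.
We apply dominated convergence and then let $K\to\infty$.
\end{proof}

\begin{prop}\label{prop:spec}
For $b\ge0$, let $T_b=U_b+K_b$, where $U_b$ is unitary and $K_b$ is compact on a
complex Hilbert space.
\begin{enumerate}[(1)]
\item The spectrum of $T_b$ in $\{|z|>1\}$ consists of isolated eigenvalues of finite
algebraic multiplicity.
\item Suppose that $U_b\to U_0$ strongly and $K_b\to K_0$ in norm as $b\to0$.
If $z_0$ is an eigenvalue of $T_0$ with $|z_0|>1$, then any neighborhood of $z_0$
contains an eigenvalue of $T_b$ for all small $b$.
\end{enumerate}
\end{prop}

\begin{proof}
For $|z|>1$, we have $z-T_b=(z-U_b)E_b(z)$ with $E_b(z)=1-(z-U_b)^{-1}K_b$.
The analytic Fredholm theorem gives (1). In (2), the compactness of $K_0$ implies
that $E_b\to E_0$ in norm, locally uniformly in $z$. Take a small closed disk
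centered at $z_0$ such that $E_0$ is invertible on its boundary. Suppose that
$T_b$ has no spectrum in this disk along a sequence $b\to0$. By the maximum
principle, $E_b(z_0)^{-1}$ is then bounded along this sequence. Hence $E_0(z_0)$ is
injective, which is a contradiction.
\end{proof}

\section{Self-similar solutions and their instability}
For $0<\alpha<1$ and $0\le b\le1$, let $P_b(r)$ be the solution of
\begin{equation}\label{ODE}
P''+\frac{d-1}rP'+(1+b^2r^2-2ibh)P=f(P),\qquad P(0)=\alpha,\quad P'(0)=0 .
\end{equation}
We identify functions of $r$ with radial functions on $\R^d$.

\begin{prop}\label{prop:P}
Fix $\alpha$. For all small $b\ge0$, the solution $P_b$ is global and
$|P_b|\le C\bra{r}^{-\theta}$, where $C,\theta>0$ are independent of $b$.
Consequently, $P_b\to P_0$ uniformly as $b\to0$. For each small $b>0$, we also have
\begin{equation}\label{Psharp}
|P_b|+\bra{r}^{-1}|P_b'|\lesssim\bra{r}^{-\mu}.
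\end{equation}
\end{prop}

\begin{proof}
Set $k=\sqrt{1+b^2r^2}$, $\ell=br/k\in[0,1)$ and $j=(d-1+\ell^2)/r$.
Then $k'/k=\ell^2/r$, $|j|\le C/r$ and $|j'|\le C/r^2$. Define
\[
\mathcal N=|P|^2+k^{-2}|P'|^2,\qquad
J=\mathcal N+k^{-2}\Bigl(j\Re(\bar PP')-\frac2{p+1}|P|^{p+1}\Bigr).
\]
Equation (\ref{ODE}) gives
\begin{align*}
(k^2J)'={}&\frac{\ell^2-(d-1)}r\,k^2\mathcal N+4bh\Im(\bar PP')\\
&+j|P|^{p+1}+\Bigl(j'-\frac{d-1}rj\Bigr)\Re(\bar PP').
\end{align*}
We have $4bh|PP'|\le2h\ell k^2\mathcal N/r$ and
$J=\mathcal N(1+O(|P|^{p-1}+r^{-1}))$. Therefore, as long as $\mathcal N$ is small and
$r$ is large,
\begin{equation}\label{Lyap}
rJ'\le\bigl(-q(\ell)+C|P|^{p-1}+Cr^{-1}\bigr)J
\end{equation}
uniformly in $b$, where
\[
q(\ell)=d-1+\ell^2-2h\ell=(1-\ell)(d-1-\ell)+2\mu\ell .
\]
Since $q>0$ on $[0,1]$, a continuity argument gives constants
$r_*,\varepsilon_*,\theta>0$, independent of $b$, with the following property.
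If $\mathcal N(r_0)<\varepsilon_*$ for some $r_0\ge r_*$, then $P_b$ is global and
$\mathcal N(r)\le C(r_0/r)^{2\theta}$ for $r\ge r_0$.

For $b=0$, the solution is real. Put $V(z)=z^2-\frac2{p+1}|z|^{p+1}$, which
increases on $[0,1]$. Then
\begin{equation}\label{mech}
\bigl(P'^2+V(P)\bigr)'=-2(d-1)P'^2/r .
\end{equation}
Hence $|P|\le\alpha$, $|P'|\le1$ and $\int_0^\infty P'^2\,dr/r<\infty$. Integrating
\[
(PP'/r)'=(P'^2-P^2+|P|^{p+1})/r-d\,PP'/r^2 ,
\]
we obtain $\int_1^\infty P^2\,dr/r<\infty$. Thus $\mathcal N(r_0)<\varepsilon_*$ for
some $r_0\ge r_*$. By continuous dependence, this remains true for small $b$,
and the first two assertions follow. For fixed $b>0$, we have
$q(\ell)=2\mu+O(r^{-2})$. Then (\ref{Lyap}) yields $J\lesssim r^{-2\mu}$, which is
(\ref{Psharp}).
\end{proof}

For $b>0$, put $A=e^{-ibr^2/2}P_b$. It satisfies
\begin{equation}\label{Aeq}
A''+\frac{d-1}rA'=-2ib\bigl(rA'-\Gamma(A)\bigr),\qquad
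\Gamma(z)=\Bigl(-\mu+\frac i{2b}\Bigr)z+\frac{f(z)}{2ib}.
\end{equation}
For $c\in\C$, the equation $rA_\infty'=\Gamma(A_\infty)$ is solved by
\[
A_\infty(r)=c\,r^{-\mu+i/(2b)}
\exp\Bigl(\frac{i|c|^{p-1}r^{2-2\gamma}}{4b(\gamma-1)}\Bigr).
\]
Since $0<h<2$, we can fix $m$ with $d/2<m<\min\{d-\mu,\mu+2\}$.

\begin{prop}\label{prop:A}
Let $b>0$ be as in Proposition \ref{prop:P}. There is $c\ne0$ such that
\begin{equation}\label{Aas}
|A-A_\infty|+r^{-1}|A'-A_\infty'|\lesssim r^{-m}\qquad(r\ge1).
\end{equation}
Moreover, $|A|\sim\bra{r}^{-\mu}$ and $|\nabla^jA|\lesssim\bra{r}^j$ for $j=1,2$.
\end{prop}

\begin{proof}
Set $Y=A'-\Gamma(A)/r$. By (\ref{Psharp}), we have $A'=Y+O(r^{-\mu-1})$.
Hence (\ref{Aeq}) gives
\[
Y'=-\Bigl(2ibr+\frac{d-1-\mu}r+\frac i{2br}\Bigr)Y
+O\bigl(r^{1-2\gamma}|Y|+r^{-\mu-2}\bigr).
\]
By the choice of $m$, we have $(r^{m-1}|Y|)'\le Cr^{m-\mu-3}$ for almost all large
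$r$. Thus $|Y|\lesssim r^{1-m}$. The function $\widetilde A=A+Y/(2ibr)$ now satisfies
\[
\widetilde A=A+O(r^{-m}),\qquad
\widetilde A'=A'-Y+O(r^{-1-m})=\Gamma(\widetilde A)/r+O(r^{-1-m}).
\]
So $\Xi=r^{\mu-i/(2b)}\widetilde A$ is bounded and
\[
\Xi'=(2ib)^{-1}r^{1-2\gamma}f(\Xi)+O(r^{\mu-m-1}).
\]
Both terms are integrable, so $\Xi$ has a limit $c$. Gronwall's inequality from
$r=\infty$ gives $\Xi-r^{\mu-i/(2b)}A_\infty=O(r^{\mu-m})$. Together with
$A'-A_\infty'=Y+(\Gamma(A)-\Gamma(A_\infty))/r$, this proves (\ref{Aas}).

By (\ref{ODE}), we have
\[
r^{d-1}\Im(\bar P_bP_b')=2bh\int_0^r|P_b(s)|^2s^{d-1}\,ds .
\]
The right-hand side is positive and increasing, so $P_b$ has no zeros. If $c$
were $0$, the left-hand side would be $O(r^{d-2m})=o(1)$. Hence $c\ne0$ and
$|A|\sim\bra r^{-\mu}$. The bounds on the derivatives follow from (\ref{Psharp})
and (\ref{Aeq}).
\end{proof}

\begin{prop}\label{prop:snake}
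If $\alpha$ is sufficiently close to $1$, then there are $\Lambda>0$ and a non-zero
odd function $\zeta\in H^2(\R^d;\C)$ such that
\begin{equation}\label{eig}
-\Delta\zeta-\zeta+f'(P_0)\zeta=-i\Lambda\zeta .
\end{equation}
\end{prop}

\begin{proof}
(Step 1) We first locate the dark ring. Let $r_\alpha$ be the first point where
$P_0=1/2$. By (\ref{ODE}), $P_0$ decreases on $[0,r_\alpha]$. As $\alpha\to1$, we have
$P_0\to1$ and $P_0'/r\to0$ locally uniformly, so $r_\alpha\to\infty$. Since
$\int_R^{r_\alpha}P_0'^2\,dr/r\le1/R$, it follows from (\ref{mech}) that
$P_0'(r_\alpha)^2+V(1/2)\to V(1)$. Thus $P_0(r_\alpha+\cdot)$ converges locally
uniformly to the solution of
\[
\kappa''+\kappa=f(\kappa),\qquad\kappa(0)=1/2,\qquad\kappa'<0,
\qquad\kappa(\mp\infty)=\pm1 .
\]
The operator $H^0=-\partial_1^2-1+p|\kappa|^{p-1}$ on $L^2(\R)$ annihilates the
positive function $e=-\kappa'/\nr{\kappa'}_{L^2(\R)}$. Hence $H^0\ge0$.

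(Step 2) On the real odd functions in $L^2(\R^d)$, consider
\[
H=-\Delta-1+p|P_0|^{p-1},\qquad B=(p-1)|P_0|^{p-1},\qquad
K(\Lambda)=B^{1/2}\frac{H}{H^2+\Lambda^2}B^{1/2}.
\]
Since $B$ vanishes at infinity, $K(\Lambda)$ is compact. It is self-adjoint, it is
norm continuous in $\Lambda>0$, and it tends to $0$ as $\Lambda\to\infty$.

Define $H^\kappa$, $B^\kappa$ and $K^\kappa$ in the same way, with $\kappa(y_1)$ in
place of $P_0$. Put $c_1=\int_\R B^\kappa e^2\,dy_1>0$ and $\Lambda_0=c_1/4$.
Write $y=(y_1,y')$, and choose a real odd $w\in L^2(\R^{d-1})$ of norm one whose
Fourier transform is supported in $\{\Lambda_0/2\le|\xi'|^2\le2\Lambda_0\}$.
On this set, $|\xi'|^2/(|\xi'|^4+\Lambda_0^2)\ge2/(5\Lambda_0)$.
Let $\phi=(B^\kappa)^{1/2}e\otimes w$, so that $\nr\phi_2^2=c_1$.
The operator $H^\kappa=H^0-\Delta_{y'}$ is non-negative and is reduced by
$e\otimes L^2(\R^{d-1})$. The projection of $(B^\kappa)^{1/2}\phi$ onto this subspace is
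$c_1e\otimes w$. Therefore
\[
\bra{\phi,K^\kappa(\Lambda_0)\phi}\ge\frac{2c_1^2}{5\Lambda_0}=\frac85\nr\phi_2^2 .
\]
By Step 1, $P_0(y_1+r_\alpha,y')\to\kappa(y_1)$ pointwise and boundedly. The
translates of $H$ thus converge to $H^\kappa$ in the strong resolvent sense, and those
of $K(\Lambda_0)$ converge strongly to $K^\kappa(\Lambda_0)$. For $\alpha$ near $1$, the
largest eigenvalue of $K(\Lambda_0)$ therefore exceeds $1$. By continuity, there are
$\Lambda>\Lambda_0$ and $\phi_*\ne0$ with $K(\Lambda)\phi_*=\phi_*$.

(Step 3) Set
\[
\zeta_1=\Lambda(H^2+\Lambda^2)^{-1}B^{1/2}\phi_*,\qquad
\zeta_2=H(H^2+\Lambda^2)^{-1}B^{1/2}\phi_* .
\]
Then $B^{1/2}\zeta_2=\phi_*$, $H\zeta_1=\Lambda\zeta_2$ and
$(H-B)\zeta_2=-\Lambda\zeta_1$. For $\zeta=\zeta_1+i\zeta_2$, the left-hand side of
(\ref{eig}) is $H\zeta_1+i(H-B)\zeta_2=-i\Lambda\zeta$.
\end{proof}

From now on we fix such an $\alpha$. For small $b\ge0$ and $1+2b\tau>0$, put
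\begin{gather*}
L(\tau)=\sqrt{1+2b\tau},\qquad\theta_b(\tau)=\int_0^\tau\frac{d\tau'}{2L(\tau')^2},\\
\psi_b(\tau,y)=L^{-2/(p-1)}e^{-i\theta_b}e^{ib|y|^2/(2L^2)}P_b(y/L).
\end{gather*}
A direct calculation using (\ref{ODE}) shows that $\psi_b$ solves (\ref{NLS}).
For $b>0$, we have $\theta_b=(2b)^{-1}\log L$. If $L_1=L(\tau_1)$, then
\begin{equation}\label{ss}
L_1^{2/(p-1)}\psi_b(\tau_1+L_1^2\tau,L_1y)=e^{-i\theta_b(\tau_1)}\psi_b(\tau,y).
\end{equation}
Let $W_b(\tau,\tau')$ be the propagator on $X$ of
\begin{equation}\label{linNLS}
\partial_\tau z=\tfrac i2\Delta z-\tfrac i2f'(\psi_b)z .
\end{equation}
We define the isometries $D_b(\tau)\zeta=L^{-d/2}e^{-i\theta_b}\zeta(\cdot/L)$ and
the operator
\[
T_b=W_b(0,1)D_b(1).
\]
It solves (\ref{linNLS}) backwards over one self-similar period. If $b>0$ and
$1+2b\tau_N=(1+2b)^N$, then (\ref{ss}) and induction on $N$ give
\begin{equation}\label{TN}
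T_b^N=W_b(0,\tau_N)D_b(\tau_N).
\end{equation}

\begin{prop}\label{prop:T}
For $\tau\ge0$, the operator $C_b(\tau)=W_b(0,\tau)-e^{-i\tau\Delta/2}$ is compact.
If $b>0$ is sufficiently small, then $T_b$ has an odd eigenvector whose eigenvalue
has modulus greater than $(1+2b)^2$.
\end{prop}

\begin{proof}
Duhamel's formula reads
\begin{equation}\label{Duh}
C_b(\tau)\zeta=\int_0^\tau W_b(0,\tau')
\Bigl[\tfrac i2f'(\psi_b(\tau'))e^{i(\tau'-\tau)\Delta/2}\zeta\Bigr]d\tau' .
\end{equation}
Hence $C_b(\tau)$ is compact by Propositions \ref{prop:LC} and \ref{prop:P}.
As $b\to0$, we have $\psi_b\to\psi_0$ uniformly on $[0,1]\times\R^d$, so
$C_b(1)\to C_0(1)$ in norm. The operators $D_b(1)$ and their adjoints converge
strongly. Thus $C_b(1)D_b(1)\to C_0(1)D_0(1)$ in norm, and Proposition \ref{prop:spec}
applies to
\[
T_b=e^{-i\Delta/2}D_b(1)+C_b(1)D_b(1)
\]
on the odd functions. Since $\psi_0=e^{-i\tau/2}P_0$, we see from (\ref{eig}) that
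$e^{-(i+\Lambda)\tau/2}\zeta$ solves (\ref{linNLS}) with $b=0$. This means that
$T_0\zeta=e^{\Lambda/2}\zeta$. As $e^{\Lambda/2}>1$ and $(1+2b)^2\to1$, the assertion follows.
\end{proof}

We fix such a $b>0$, and write $T=T_b$ and $\Psi(t,x)=\psi_b(t-\frac1{2b},x)$ for $t>0$.

\section{Construction of approximate solutions}
With $c$ as in Proposition \ref{prop:A}, put
\[
g_0(\xi)=c\,(2b)^{-d/2}\bigl(|\xi|/(2b)\bigr)^{-\mu+i/(2b)}.
\]
We call $\eta\in C_c^\infty(\R^d)$ a cutoff if $0\le\eta\le1$ and all positive
powers of $\eta$ are smooth. Let $\mathcal G$ be the set of finite sums
\[
g=\eta_0g_0+\sum_{j\ge1}c_j\eta_j ,
\]
where $c_j\in\C$, the $\eta_j$ are cutoffs with disjoint supports, and $\eta_0=1$ near
$0$. Since $\mu<d/2$, we have $\mathcal G\subset L^2$.

\begin{lem}\label{lem:app}
There is $\delta\in(0,1)$ with the following property. For any $g\in\mathcal G$, there
is a real $C^2$ function $\ua$, defined for large $t$ and supported in $\{|x|<t\}$,
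such that
\begin{gather}
\nr{\mathcal E(t)}_2\lesssim t^{-1-h/2-\delta},\qquad
\mathcal E:=(\Box+1)\ua+F(\ua),\label{res}\\
|\ua(t,x)|\lesssim t^{-1/(p-1)}\bra{x/\sqrt t}^{-\mu},\label{size}\\
\lim_{t\to\infty}t^{1/(p-1)}\nr{\ua(t)-\Re(e^{-it}\Psi(t))}_\infty=0,\label{core}\\
\lim_{t\to\infty}\nr{\D\ua(t)-U(t)\Phi[g]}_{\mh}=0 .\label{scat}
\end{gather}
If $g$ is radial, then so is $\ua$.
\end{lem}

\begin{proof}
(Step 1) We define the amplitude. Inside the light cone we use the coordinates
$(\rho,x)$, and we set $r=|x|/\sqrt{2b\rho}$. For $a=a(\rho,x)$, we have
\begin{equation}\label{box}
(\Box+1)(e^{-i\rho}a)=e^{-i\rho}(-\mathcal La+\mathcal Ra),
\end{equation}
where
\[
\mathcal L=2i\Bigl(\partial_\rho+\frac x\rho\cdot\nabla+\frac d{2\rho}\Bigr)+\Delta,
\qquad
\mathcal R=\partial_\rho^2+\frac2\rho x\cdot\nabla\partial_\rho+\frac d\rho\partial_\rho .
\]
Define
\begin{align*}
\ain&=(2b\rho)^{-1/(p-1)-i/(4b)}A(r)=e^{-i|x|^2/(2\rho)}\Psi(\rho,x),\\
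\aout&=\rho^{-d/2}g(x/\rho)
\exp\Bigl(\frac{i|g(x/\rho)|^{p-1}\rho^{1-\gamma}}{2(\gamma-1)}\Bigr).
\end{align*}
By (\ref{Aeq}) and by differentiation at fixed $x/\rho$, respectively, we obtain
\begin{equation}\label{inout}
\mathcal L\ain=f(\ain),\qquad\mathcal L\aout=f(\aout)+\Delta\aout .
\end{equation}
When $|x|/\rho$ is small, the choice of $g_0$ gives
$\aout=(2b\rho)^{-1/(p-1)-i/(4b)}A_\infty(r)$.
Take a smooth $\chi_0:\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on
$[2,\infty)$. Put
\[
\chi=\chi_0(r/\rho^{1/20}),\qquad a=\chi\ain+(1-\chi)\aout,\qquad
M=\rho^{-1/(p-1)}\bra r^{-\mu}.
\]
Then $|a|\lesssim M$ and $M^{p-1}\le\rho^{-1}$. On the support of $a$, we have
$|x|\lesssim\rho\sim t$ and $r\sim|x|/\sqrt t$. The derivatives of $\rho$ of order
$j$ in $(t,x)$ are $O(\rho^{1-j})$ there.

(Step 2) We add a corrector. By (\ref{norm}), the even $C^1$ function
$\cos\theta-F(\cos\theta)$ is orthogonal to $e^{\pm i\theta}$. Hence there is a
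$2\pi$-periodic function $\varphi\in C^3$ with
$\varphi''+\varphi=\cos\theta-F(\cos\theta)$. Put $Q(z)=|z|^p\varphi(\arg z)$, so that
\begin{equation}\label{corr}
(\partial_\theta^2+1)Q(e^{-i\theta}a)=\Re(e^{-i\theta}f(a))-F(\Re(e^{-i\theta}a)).
\end{equation}
We define
\[
\ua=\Re(e^{-i\rho}a)+Q(e^{-i\rho}a),
\]
and extend it by zero. By Proposition \ref{prop:A}, $|a|\sim M$ for
$r\le2\rho^{1/20}$ and large $\rho$. Elsewhere, $a$ is locally zero or the product of a
cutoff, evaluated at $x/\rho$, and a smooth non-vanishing function. Thus $\ua\in C^2$.

The bound (\ref{size}) is clear, and $\Psi$ satisfies the same bound. So it suffices
to check (\ref{core}) for $|x|\le R\sqrt t$ with $R$ fixed. There $a=\ain$,
$\rho/t\to1$, $\rho+|x|^2/(2\rho)=t+O(t^{-1})$ and $|Q|\lesssim M/\rho$, which gives
(\ref{core}).

(Step 3) We estimate the residual. Let $\partial$ denote derivatives in $(t,x)$.
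By (\ref{box}), (\ref{corr}) and the chain rule, we have
$|\mathcal E|\lesssim|\mathcal La-f(a)|+\mathcal E_1$, where
\[
\mathcal E_1=|\mathcal Ra|+\rho^{-1}|a|^p+|a|^{2p-1}
+|a|^{p-1}(|\partial a|+|\partial^2a|)+|a|^{p-2}|\partial a|^2 .
\]
The last term is read as $0$ where $a=0$. For $r\ge1$ and $i+j\le2$, the definition
of $\mathcal G$ gives
\begin{equation}\label{symb}
|(\rho\partial_\rho)^i\nabla^j\aout|\lesssim|x|^{-j}M,\qquad
|\partial\aout|^2\lesssim|x|^{-2}M|\aout| .
\end{equation}
The second bound uses the smoothness of $\eta_j^{1/2}$. By (\ref{inout}),
\begin{align*}
\mathcal La-f(a)={}&(1-\chi)\Delta\aout+[\mathcal L,\chi](\ain-\aout)\\
&+\chi f(\ain)+(1-\chi)f(\aout)-f(a).
\end{align*}
This vanishes for $r\le\rho^{1/20}$. On the support of $\nabla\chi$, we have
\[
|\partial_\rho\chi|+\rho^{-1}|x||\nabla\chi|+|\Delta\chi|\lesssim\rho^{-1},\qquad
|\nabla\chi|\lesssim\rho^{-1/2}r^{-1}.
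\]
The last three terms together are $O(M^{p-1}|\ain-\aout|)$, and they vanish outside
$\{0<\chi<1\}$. Using (\ref{Aas}), (\ref{symb}) and $m<\mu+2$, we obtain
\begin{equation}\label{e1}
|\mathcal La-f(a)|\lesssim\rho^{-1-1/(p-1)}r^{-m}\mathbf 1_{\{r\ge\rho^{1/20}\}}.
\end{equation}
For $r\ge2\rho^{1/20}$, (\ref{symb}) and $|x|\lesssim\rho$ give
$\mathcal E_1\lesssim M|x|^{-2}$, which obeys the same bound.
For $r\le2\rho^{1/20}$, Proposition \ref{prop:A} gives
\[
|\partial^ja|\lesssim\rho^{-1/(p-1)-j/2}\bra r^{2j}\quad(j=1,2),\qquad
|\mathcal Ra|\lesssim\rho^{-1/(p-1)-2}\bra r^4 .
\]
Since $|a|\sim M$ and $\mu<2$, it follows that
\begin{equation}\label{e2}
\mathcal E_1\lesssim\rho^{-3/2-1/(p-1)}\bra r^6\qquad(r\le2\rho^{1/20}).
\end{equation}
We take $L^2$-norms in (\ref{e1}) and (\ref{e2}), using $d/4-1/(p-1)=-h/2$ and $d\le4$.
This yields
\[
\nr{\mathcal E(t)}_2\lesssim t^{-1-h/2}\bigl(t^{-(m-d/2)/20}+t^{-1/2+8/20}\bigr),
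\]
which proves (\ref{res}).

(Step 4) We identify the final state. For $0<\varepsilon<\min\{h,2\gamma-2\}$,
(\ref{size}) gives
\[
\nr{F(\ua(t))}_2\lesssim t^{-1-h/2}
\nr{\bra y^{-\mu-\varepsilon}}_{L^2(|y|\le\sqrt t)}\lesssim t^{-1-\varepsilon/2}.
\]
Thus $(\Box+1)\ua\in L^1L^2$ for large $t$, and $U(-t)\D\ua(t)$ converges in $\mh$.
Consider the difference $\ua-\Re(e^{-i\rho}\rho^{-d/2}g(x/\rho))$. On
$\{r\le2\rho^{1/20}\}$, it is $O(\rho^{-1/(p-1)}r^{-\mu})$, with $L^2$-norm
$O(t^{-h/2+h/20})$. Elsewhere it is $O(M(r^{2-2\gamma}+\rho^{-1}))$, and $M$ is bounded in
$L^2$ on the support of $a$. Hence the difference tends to $0$ in $L^2$, and
Proposition \ref{prop:SP} gives (\ref{scat}).
\end{proof}

\section{The linearized Klein-Gordon flow}
Fix $g\in\mathcal G$ and a positive integer $N$. Set
\[
L_n=(1+2b)^{Nn/2},\qquad t_n=\frac{L_n^2}{2b},\qquad
\theta_n=\frac{\log L_n}{2b},\qquad I_n=[t_n,t_{n+1}].
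\]
Then $t_{n+1}=t_n+L_n^2\tau_N$. We define isometries $J_n$ of $\mh$ onto $X$ by
\[
(J_n\Phi)(y)=L_n^{d/2}e^{i(t_n+\theta_n)}(\omega\Phi_1+i\Phi_2)(L_ny).
\]
For large $n$, let $S_n:X\to X$ be the map $J_{n+1}\D v(t_{n+1})\mapsto J_n\D v(t_n)$,
where $v$ solves $(\Box+1)v+F'(\ua)v=0$ on $I_n$.
Because of high frequencies, we cannot expect $S_n$ to converge in norm. The next
proposition is a sufficient substitute, since its bound does not depend on $N$.

\begin{prop}\label{prop:lin}
We have $\displaystyle\limsup_{n\to\infty}\nr{S_n-T^N}\le2$.
\end{prop}

\begin{proof}
(Step 1) For $0\le\tau\le\tau_N$, put $\vartheta_n(\tau)=t_n+\theta_n+L_n^2\tau$ and
\[
z(\tau,y)=L_n^{d/2}e^{i\vartheta_n(\tau)}(\omega v+i\partial_tv)(t_n+L_n^2\tau,L_ny).
\]
Then $z(0)=J_n\D v(t_n)$ and $z(\tau_N)=D_b(\tau_N)J_{n+1}\D v(t_{n+1})$.
With $\omega_n=\sqrt{1-L_n^{-2}\Delta}$ and $\Omega_n=L_n^2(\omega_n-1)$, the equation
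for $v$ becomes
\begin{equation}\label{zn}
\partial_\tau z=-i\Omega_nz+V_n(\tau)z,\qquad
V_n\zeta=-ie^{i\vartheta_n}q_n\Re(e^{-i\vartheta_n}\omega_n^{-1}\zeta).
\end{equation}
Here, $q_n(\tau,y)=F'\bigl(L_n^{2/(p-1)}\ua(t_n+L_n^2\tau,L_ny)\bigr)$.
By (\ref{size}), (\ref{core}) and (\ref{ss}), we have
\begin{equation}\label{qn}
|q_n|\lesssim\bra y^{2-2\gamma},\qquad
\sup_{\tau,y}\bigl|q_n-F'(\Re(e^{-i\vartheta_n}\psi_b))\bigr|\to0 .
\end{equation}
The propagators $\widetilde W_n(\tau,\tau')$ of (\ref{zn}) are therefore uniformly
bounded. Put $\widetilde C_n=\widetilde W_n(0,\tau_N)-e^{i\tau_N\Omega_n}$. By (\ref{TN}),
\[
S_n-T^N=\bigl(e^{i\tau_N\Omega_n}-e^{-i\tau_N\Delta/2}
+\widetilde C_n-C_b(\tau_N)\bigr)D_b(\tau_N).
\]
It thus suffices to show that $\widetilde C_n\to C_b(\tau_N)$ in norm.

(Step 2) We prove strong convergence by averaging. Put
\[
V(\tau,\vartheta)\zeta=-ie^{i\vartheta}F'(\Re(e^{-i\vartheta}\psi_b(\tau)))
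\Re(e^{-i\vartheta}\zeta).
\]
By (\ref{norm}), the mean of $e^{i\vartheta}F(\Re(e^{-i\vartheta}\psi))$ over
$\vartheta$ is $f(\psi)/2$. Differentiating in $\psi$, we see that the mean of
$V(\tau,\vartheta)$ is $-\frac i2f'(\psi_b(\tau))$.

Let $z\in C([0,\tau_N];X)$ solve (\ref{linNLS}) with $z(\tau_N)=\zeta$. We claim that
\begin{equation}\label{avg}
e^{-i(\tau-\tau_N)\Omega_n}\zeta
+\int_{\tau_N}^\tau e^{-i(\tau-\tau')\Omega_n}V_n(\tau')z(\tau')\,d\tau'\to z(\tau)
\end{equation}
in $X$, uniformly in $\tau$. The vectors $z(\tau')$ and $V(\tau',\vartheta)z(\tau')$ form
compact sets, and $\omega_n^{-1}\to1$ and $e^{-i\tau\Omega_n}\to e^{i\tau\Delta/2}$
strongly. By (\ref{qn}), we may thus replace the integrand by
\[
e^{i(\tau-\tau')\Delta/2}V(\tau',\vartheta_n(\tau'))z(\tau').
\]
The function $e^{-i\tau'\Delta/2}V(\tau',\vartheta)z(\tau')$ is continuous, and it is
periodic in $\vartheta$. Since $\vartheta_n'=L_n^2\to\infty$, it can be replaced by its
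mean in the limit. Duhamel's formula for (\ref{linNLS}) now gives (\ref{avg}).
Gronwall's inequality then yields $\widetilde W_n(0,\tau_N)\zeta\to z(0)$. Hence
$\widetilde C_n\to C_b(\tau_N)$ strongly.

(Step 3) Let $\zeta_n\rightharpoonup0$. As in (\ref{Duh}), we obtain from (\ref{qn})
\[
\nr{\widetilde C_n\zeta_n}_2\lesssim\int_0^{\tau_N}
\nr{\bra y^{2-2\gamma}e^{-i(\tau-\tau_N)\Omega_n}\omega_n^{-1}\zeta_n}_2\,d\tau .
\]
Since $\omega_n^{-1}\zeta_n\rightharpoonup0$, this tends to $0$ by Proposition
\ref{prop:LC}. The same holds along any subsequence.

If norm convergence failed, there would be unit vectors $\zeta_n\rightharpoonup\zeta$,
along a subsequence, with $(\widetilde C_n-C_b(\tau_N))\zeta_n$ bounded away from $0$.
However, $(\widetilde C_n-C_b(\tau_N))\zeta\to0$ by Step 2,
$\widetilde C_n(\zeta_n-\zeta)\to0$ by what we have just shown, and
$C_b(\tau_N)(\zeta_n-\zeta)\to0$ by compactness. This is a contradiction.
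\end{proof}

\section{Proof of the main theorem}
We put $\mathcal B=\{\Phi[g]\,;\,g\in\mathcal G\}$, fix $g\in\mathcal G$, and first
prove (1).

(Step 1) We split the space $X$. By Propositions \ref{prop:spec} and \ref{prop:T}, we
can choose $\beta\in(h/2,h/2+\delta)$ such that the spectrum of $T$ does not meet the
circle of radius $\varrho=(1+2b)^\beta$. Let $\Pi_u$ and $\Pi_s$ be the Riesz
projections for the parts of the spectrum outside and inside this circle. They act on
the real space $X$ and commute with the reflection $y_2\mapsto-y_2$. Denote their
ranges by $X_u$ and $X_s$. Since $\beta<2$, Proposition \ref{prop:T} provides an odd
vector $e_*\in X_u$ with $\nr{e_*}_2=1/4$.

Let $c_*=\max\{\nr{\Pi_u},\nr{\Pi_s}\}$. By the spectral radius formula, we can fix $N$
so large that $\mathcal M=\varrho^{-N}T^N$ and $\mathcal M_u=\mathcal M|_{X_u}$ satisfy
\begin{equation}\label{dich}
\nr{\mathcal M|_{X_s}}\le\frac14,\qquad\nr{\mathcal M_u^{-1}}\le\frac14,\qquad
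3\varrho^{-N}\le\frac1{8c_*}.
\end{equation}
We use the notation of Section 5 with this $N$.

(Step 2) We solve the equation on one interval. The function $u=\ua+v$ solves
(\ref{NLKG}) if and only if
\begin{equation}\label{veq}
(\Box+1)v+F'(\ua)v=-\mathcal E-\mathcal Q(v),
\end{equation}
where $\mathcal Q(v)=F(\ua+v)-F(\ua)-F'(\ua)v$.
By (\ref{size}), the integrals $\int_{I_n}\nr{\ua}_\infty^{p-1}dt$ are bounded in $n$.
Hence Proposition \ref{prop:St} and Gronwall's inequality give
\begin{equation}\label{linest}
\nr v_{Z(I_n)}\le C_0\bigl(\nr{\D v(t_{n+1})}_\mh
+\nr{(\Box+1)v+F'(\ua)v}_{L^1(I_n;L^2)}\bigr)
\end{equation}
with $C_0$ independent of $n$. For any $\varepsilon>0$, the homogeneity of $F'$ implies
\[
|\mathcal Q(v)-\mathcal Q(w)|\le
\bigl(\varepsilon|\ua|^{p-1}+C_\varepsilon(|v|+|w|)^{p-1}\bigr)|v-w| .
\]
H\"older's inequality in time and (\ref{exps}) give
$\nr v_{L^p(I_n;L^{2p})}^p\lesssim t_n^{(p-1)h/2}\nr v_{Z(I_n)}^p$.
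On the ball of radius $2C_0t_n^{-\beta}$ in $Z(I_n)$, we thus have
\[
\nr{\mathcal Q(v)-\mathcal Q(w)}_{L^1(I_n;L^2)}\lesssim
\bigl(\varepsilon+C_\varepsilon t_n^{(p-1)(h/2-\beta)}\bigr)\nr{v-w}_{Z(I_n)} .
\]
Since $\beta>h/2$, the Lipschitz constant of $\mathcal Q$ on this ball tends to $0$ as
$n\to\infty$. Moreover, $\nr{\mathcal E}_{L^1(I_n;L^2)}=o(t_n^{-\beta})$ by (\ref{res}).

Let $n$ be large, and let $e\in X$ with $\nr e_2\le1$. By (\ref{linest}) and the
contraction principle, (\ref{veq}) has a unique solution $v$ in this ball with
$J_{n+1}\D v(t_{n+1})=t_{n+1}^{-\beta}e$. Define $G_n$ by
\[
t_n^\beta J_n\D v(t_n)=\mathcal Me+G_n(e).
\]
We have $t_n^\beta t_{n+1}^{-\beta}=\varrho^{-N}$. Hence (\ref{linest}) shows that
$G_n(0)\to0$, and that the Lipschitz constant of $G_n-\varrho^{-N}(S_n-T^N)$ tends to $0$.
By Proposition \ref{prop:lin} and (\ref{dich}), there is $n_0$ such that
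\begin{equation}\label{G}
\nr{G_n(0)}_2\le\frac1{4c_*},\qquad
\nr{G_n(e)-G_n(e')}_2\le\frac{\nr{e-e'}_2}{8c_*}\qquad(n\ge n_0).
\end{equation}

(Step 3) We join the intervals. Consider sequences $\mathbf e=(e_n)_{n\ge n_0}$ in $X$
with
\[
|\mathbf e|:=\sup_n\max\{\nr{\Pi_se_n}_2,\nr{\Pi_ue_n}_2\}\le\frac12 .
\]
For $\nu\in[-1,1]$, define $\mathbf e\mapsto\widetilde{\mathbf e}$ by
$\Pi_u\widetilde e_{n_0}=\nu e_*$ and, for $n\ge n_0$,
\[
\Pi_s\widetilde e_n=\mathcal M\Pi_se_{n+1}+\Pi_sG_n(e_{n+1}),\qquad
\Pi_u\widetilde e_{n+1}=\mathcal M_u^{-1}\Pi_u\bigl(e_n-G_n(e_{n+1})\bigr).
\]
By (\ref{dich}) and (\ref{G}), this map has Lipschitz constant at most $1/2$, and the
image of $0$ has norm at most $1/4$. It therefore has a unique fixed point, which is
Lipschitz in $\nu$. The fixed point satisfies
\[
e_n=\mathcal Me_{n+1}+G_n(e_{n+1})\qquad(n\ge n_0).
\]
This means that the solutions from Step 2 have matching Cauchy data at the times $t_n$.
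They form a solution $v_\nu$ of (\ref{veq}) on $[t_{n_0},\infty)$ with
\[
\nr{\D v_\nu(t)}_\mh\lesssim t^{-\beta},\qquad
t_{n_0}^\beta\Pi_uJ_{n_0}\D v_\nu(t_{n_0})=\nu e_* .
\]
We extend $u_\nu=\ua+v_\nu$ to a global solution of (\ref{NLKG}). The first relation
and (\ref{scat}) give $u_\nu\in\mathcal W(\Phi[g])$. The second shows that the $u_\nu$ are
distinct. The continuity of $\nu\mapsto\D u_\nu(0)$ follows from the well-posedness of
the Cauchy problem. This proves (1).

(Step 4) It remains to prove (2) and (3). Step functions are dense in $L^2$, the
indicator function of a cube can be approximated by cutoffs supported in its interior,
and $\nr{\eta_0g_0}_2$ is small if $\eta_0$ has small support. Hence $\mathcal G$ is
dense in $L^2$, which gives (2).

For (3), fix a radial cutoff $\eta$ which equals $1$ near $0$, and put
$g_\varepsilon=\eta(\cdot/\varepsilon)g_0$ for $0<\varepsilon\le1$. The part of $g_0$
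localized to $|\xi|\sim2^{-j}$ has $H^\sigma$-norm $O(2^{-j(h-\sigma)})$ for $j\ge0$.
Summing in $j$, we obtain
\[
\nr{\Phi[g_\varepsilon]}_{\mh^{s,\sigma}}
=\nr{\bra\xi^{s-1}g_\varepsilon}_{H^\sigma}\lesssim\varepsilon^{h-\sigma}\to0
\qquad(0\le\sigma<h).
\]
For $g=g_\varepsilon$, both $\Phi[g]$ and $\ua$ are radial. If $u_\nu$ is radial, then
$\Pi_uJ_{n_0}\D v_\nu(t_{n_0})$ is even in $y_2$. Since $e_*$ is odd and non-zero, this
forces $\nu=0$. Theorem \ref{thm:main} is proved. \qed

\begin{thebibliography}{99}
\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, Non-uniqueness of Leray solutions of the forced Navier-Stokes equations, Ann. of Math. 196 (2022), 415--455.
\bibitem{Brenner} P. Brenner, On scattering and everywhere defined scattering operators for nonlinear Klein-Gordon equations, J. Differential Equations 56 (1985), 310--344.
\bibitem{CGM} X. Cheng, Z. Guo and S. Masaki, Scattering for the mass-critical nonlinear Klein-Gordon equations in three and higher dimensions, Vietnam J. Math. 51 (2023).
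\bibitem{DS} J. Dahne and V. \v Sver\'ak, Non-uniqueness for the complex Ginzburg-Landau equation, arXiv:2609.08985.
\bibitem{GV} J. Ginibre and G. Velo, Time decay of finite energy solutions of the nonlinear Klein-Gordon and Schr\"odinger equations, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 43 (1985), 399--442.
\bibitem{Glassey} R. T. Glassey, On the asymptotic behavior of nonlinear wave equations, Trans. Amer. Math. Soc. 182 (1973), 187--200.
\bibitem{HN08} N. Hayashi and P. I. Naumkin, Scattering operator for nonlinear Klein-Gordon equations in higher space dimensions, J. Differential Equations 244 (2008), 188--199.
\bibitem{HN09} N. Hayashi and P. I. Naumkin, Scattering operator for nonlinear Klein-Gordon equations, Commun. Contemp. Math. 11 (2009), 771--781.
\bibitem{Hor} L. H\"ormander, The Analysis of Linear Partial Differential Operators I, Springer, 2003.
\bibitem{JS} H. Jia and V. \v Sver\'ak, Are the incompressible 3d Navier-Stokes equations locally ill-posed in the natural energy space?, J. Funct. Anal. 268 (2015), 3734--3766.
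\bibitem{KW} O. Kavian and F. B. Weissler, Self-similar solutions of the pseudo-conformally invariant nonlinear Schr\"odinger equation, Michigan Math. J. 41 (1994), 151--173.
\bibitem{KSV} R. Killip, B. Stovall and M. Visan, Scattering for the cubic Klein-Gordon equation in two space dimensions, Trans. Amer. Math. Soc. 364 (2012), 1571--1631.
\bibitem{KT} E. A. Kuznetsov and S. K. Turitsyn, Instability and collapse of solitons in media with a defocusing nonlinearity, Sov. Phys. JETP 67 (1988), 1583--1588.
\bibitem{LS} H. Lindblad and A. Soffer, A remark on long range scattering for the nonlinear Klein-Gordon equation, J. Hyperbolic Differ. Equ. 2 (2005), 77--89.
\bibitem{MNO} S. Machihara, K. Nakanishi and T. Ozawa, Small global solutions and the nonrelativistic limit for the nonlinear Dirac equation, Rev. Mat. Iberoamericana 19 (2003), 179--194.
\bibitem{MMP} R. Mandel, E. Montefusco and B. Pellacci, Oscillating solutions for nonlinear Helmholtz equations, Z. Angew. Math. Phys. 68 (2017), Art. 121.
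\bibitem{MS} S. Masaki and J. Segata, Modified scattering for the quadratic nonlinear Klein-Gordon equation in two dimensions, Trans. Amer. Math. Soc. 370 (2018), 8155--8170.
\bibitem{MN} N. Masmoudi and K. Nakanishi, From nonlinear Klein-Gordon equation to a system of coupled nonlinear Schr\"odinger equations, Math. Ann. 324 (2002), 359--389.
\bibitem{Matsumura} A. Matsumura, On the asymptotic behavior of solutions of semi-linear wave equations, Publ. Res. Inst. Math. Sci. 12 (1976), 169--189.
\bibitem{Murphy} J. Murphy, Random data final-state problem for the mass-subcritical NLS in $L^2$, Proc. Amer. Math. Soc. 147 (2019), 339--350.
\bibitem{Nak99} K. Nakanishi, Energy scattering for nonlinear Klein-Gordon and Schr\"odinger equations in spatial dimensions 1 and 2, J. Funct. Anal. 169 (1999), 201--225.
\bibitem{Nak01} K. Nakanishi, Asymptotically-free solutions for the short-range nonlinear Schr\"odinger equation, SIAM J. Math. Anal. 32 (2001), 1265--1271.
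\bibitem{NY} K. Nakanishi and T. Yamamoto, Randomized final-data problem for systems of nonlinear Schr\"odinger equations and the Gross-Pitaevskii equation, Math. Res. Lett. 26 (2019), 253--279.
\bibitem{RT} F. Rousset and N. Tzvetkov, A simple criterion of transverse linear instability for solitary waves, Math. Res. Lett. 17 (2010), 157--169.
\bibitem{Sasaki} H. Sasaki, Small data scattering for the three-dimensional nonlinear Klein-Gordon equation with power $5/3<p\le9/5$, arXiv:2612.33908.
\bibitem{Strauss} W. A. Strauss, Nonlinear scattering theory at low energy, J. Funct. Anal. 41 (1981), 110--133; sequel, ibid. 43 (1981), 281--293.
\bibitem{Vishik} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, arXiv:1805.09426 and arXiv:1805.09440.
\end{thebibliography}
\end{document}
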